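\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\id}{\mathrm{id}}

\title{The optimal speed of Arnold diffusion in the restricted 3-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

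\begin{document}

\begin{abstract}
We determine how fast the angular momentum $G$ of the massless body can grow in the restricted planar elliptic 3-body problem. For all positive masses of the primaries and every eccentricity in $(0,1)$, there are orbits with $G(t)^3\sim\frac{15}{8}\log t$ as $t\to\infty$. Outside a fixed disc containing the primaries, no orbit does better. More precisely, the shortest time in which $G$ can drift up to a large value $G_2$ is $\exp\big(\frac{8}{15}G_2^3(1+o(1))\big)$, and every evolution of $G$ at large values which is slightly slower than this is realized, up to a bounded error, by an orbit.

This extends the theorem of Guardia, Paradela and Seara, who obtained a finite drift, with no estimate of the time, for unequal masses and small eccentricity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Arnold \cite{Arn} discovered that the actions of a nearly integrable Hamiltonian system can drift over large distances, and he expected this to happen in the 3-body problem. Nekhoroshev \cite{Nek} proved that, in non-degenerate analytic systems, such a drift needs an exponentially long time. The two results raise the question of the true speed of the drift. Optimal speeds are known for a priori unstable systems \cite{BBB,Tre}. When the splitting of the separatrices is exponentially small, the question has mostly been studied through examples designed for the purpose, as in \cite{MS}.

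We answer it for the restricted planar elliptic 3-body problem (RPE3BP). Here two primaries move on Keplerian ellipses, and a body of zero mass moves in their plane under their attraction. When its angular momentum $G$ is large, this body sees almost a point mass. The problem is then nearly integrable, with $1/G$ as its only small parameter. We construct orbits along which $G$ drifts without bound, and we prove a stability estimate with the same leading constant in the exponent.

\subsection{Main result}

Identify the plane with $\mathbb C$. The primaries have masses $1-\mu$ and $\mu\in(0,1/2]$, and positions $\mu w(t)$ and $-(1-\mu)w(t)$, where
\begin{equation}\label{eq:w}
w=\cos\psi-\zeta\pm i\sqrt{1-\zeta^2}\,\sin\psi,\qquad t=\psi-\zeta\sin\psi .
\end{equation}
The number $\zeta\in(0,1)$ is their eccentricity, and the sign is their sense of rotation. The RPE3BP has the Hamiltonian
\[
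H(q,p,t)=\frac{|p|^2}{2}-\frac{1-\mu}{|q-\mu w(t)|}-\frac{\mu}{|q+(1-\mu)w(t)|}.
\]
We write $G=|q\wedge p|$.

\begin{thm}\label{thm:main}
For every $\mu\in(0,1/2]$ and every $\zeta\in(0,1)$ there are constants $G_*,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] \emph{Instability.} Let $\varphi:[0,\infty)\to[G_*,\infty)$ be any $C^1$ function with
\[
|\varphi'|\le\exp\Big(-\frac{8}{15}\varphi^3-\varphi^{5/2}\Big).
\]
Then there is an orbit with $|G(t)-\varphi(t)|\le3$ and $|q(t)|\ge G(t)^2/3$ for all $t\ge0$.
\item[(ii)] \emph{Stability.} Every orbit segment in $\{|q|\ge4\}$ with $G(t_0)=G_0\ge G_*$ satisfies
\[
|G(t)-G_0|<G_0^{1/2}\qquad\text{for}\qquad|t-t_0|\le\exp\Big(\frac{8}{15}G_0^3-CG_0^{29/10}\Big).
\]
\end{enumerate}
\end{thm}

Let $T_{\min}(G_1,G_2)$ be the infimum of the times $T>0$ for which some orbit segment in $\{|q|\ge4\}$ has $G(t_0)\le G_1$ and $G(t_0+T)\ge G_2$.

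\begin{cor}\label{cor:main}
Let $\mu\in(0,1/2]$ and $\zeta\in(0,1)$.
\begin{enumerate}
\item[(a)] If $G_*+3\le G_1\le G_2-G_2^{1/2}$, then
\[
\log T_{\min}(G_1,G_2)=\frac{8}{15}G_2^3+O\big(G_2^{29/10}\big).
\]
\item[(b)] Every orbit defined for all $t\ge0$ satisfies
\[
\limsup_{t\to\infty,\ |q(t)|\ge4}\ \frac{G(t)^3}{\log t}\le\frac{15}{8}.
\]
\item[(c)] For every $A\in(0,15/8]$ there is an orbit with $|q(t)|\to\infty$ and $G(t)^3/\log t\to A$.
\end{enumerate}
\end{cor}

\begin{rem}
The constant $15/8$ does not depend on $\mu$ or $\zeta$. A restriction such as $|q|\ge4$ is necessary, because $G$ takes arbitrarily large values for a short time during close encounters with a primary. We do not compute $G_*$ and we prove nothing below this threshold. The error exponents $5/2$ and $29/10$ are not claimed to be optimal.
\end{rem}

\subsection{Previous results}

Drift of the angular momentum along nearly parabolic orbits of the RPE3BP was proved by Delshams, Kaloshin, de la Rosa and Seara \cite{DKRS}, after work of Xia \cite{Xia}. They reach values $G_2\le c/\zeta$, provided $\mu$ is exponentially small in $G_2^3$. Guardia, Paradela and Seara removed the smallness of $\mu$.

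\begin{thm}[{\cite[Theorem 1.1]{GPS}}]\label{thm:GPS}
Given $\mu\in(0,1/2)$, there is $G_*$ such that, whenever $\zeta>0$ and $G_*\le G_1<G_2\le\zeta^{-1/3}$, some orbit passes from $\{G\le G_1\}$ to $\{G\ge G_2\}$.
\end{thm}

Still for unequal masses and small eccentricity, Guardia and Paradela \cite{GP} constructed orbits which are almost dense in a large normally hyperbolic lamination. Very recently Hu and Wu \cite{HW} treated all $\mu$ and $\zeta$. They computed the first harmonic of the splitting of the parabolic manifolds, and deduced horseshoes and oscillatory motions. They also announce companion papers on unbounded growth of the angular momentum in the planar problem and on its divergence in the spatial one. We have not seen those papers, and we claim no priority for unbounded growth as such. Neither the results above nor that announcement gives a rate. The new content of Theorem \ref{thm:main} is the rate and its optimality. Its proof does not use these results.

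Drift times of order $1/\zeta$ have been obtained in other parts of the phase space, for specific masses and small $\zeta$. See \cite{CG} for a computer-assisted proof, and \cite{GKMR} for a result conditional on hypotheses checked numerically. In those regimes the splitting is not exponentially small.

\subsection{Main tools for the proof of Theorem \ref{thm:main}}

The constant $8/15$ has a simple heuristic explanation. Let $I$ be minus the energy of the massless body, and let $P(I)=2\pi(2I)^{-3/2}$ be its period. Put $\eps=e^{-G^3/3}$. One passage through the pericentre changes $I$, and an adiabatic invariant $\cJ\approx G$, by about $\eps$. This alters the time of the next passage by $|P'(I)|\eps$. The motion can be chaotic only if this quantity is not small, that is, if $I\lesssim\eps^{2/5}$. A unit drift then takes $\eps^{-1}$ revolutions, each lasting at least $\eps^{-3/5}$. The total is $\eps^{-8/5}=e^{8G^3/15}$. The exponent $2/5$ for the width of the chaotic layer is known in the physics literature on the Kepler map \cite{Pet,CV,She}.

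Three things are needed to make this rigorous.

\begin{itemize}
\item \emph{The changes of $I$ and $\cJ$ must be independent on every level curve of $\cJ$.} We continue the level curve to complex values of the argument of the pericentre, with imaginary part about $\log G$. There the Melnikov approximation is valid for all $\mu$ and $\zeta$, and it is given by an entire function with infinitely many zeros. The argument principle then excludes any linear relation between the two changes.
\item \emph{The drift must be realized at almost every revolution.} We follow an arc of initial conditions and select a subarc at each return. We control the arc also at the returns where the splitting is too small to expand it. No transition chain is used.
\item \emph{There must be no faster mechanism outside the chaotic layer.} We prove an estimate of Nekhoroshev type which covers the whole range from circular orbits to the edge of the layer.
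\end{itemize}

Several ingredients come from earlier work. We use McGehee's compactification \cite{McG} and Neishtadt's averaging \cite{Nei}. The invariant $\cJ$ comes from interpolating a map close to the identity, as in \cite{GPS}. The analysis near the complex singularity of the parabola is in the tradition of \cite{GMS,GPS}. Independent complex coordinates $q,\bar q$, and the contour shift in Lemma \ref{lem:zeros}, are also used in \cite{HW}. The stability proof adapts Lochak's use of periodic frequencies \cite{Loc}. The control of the derivatives of the arcs is an elementary version of Yomdin's reparametrization \cite{Yom}.

\subsection{Organization of the article}

Section \ref{sec:proof} states four intermediate theorems and deduces Theorem \ref{thm:main} and Corollary \ref{cor:main} from them. They are proved in Sections \ref{sec:return} to \ref{sec:drift}. Appendix \ref{app:kepler} describes the 2-body problem near a complex collision, and Appendix \ref{app:av} contains the averaging lemma.

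From now on $\mu$ and $\zeta$ are fixed, and $G_0$ is a large reference value of the angular momentum. The letters $C$ and $c$ denote positive constants independent of $G_0$. The symbols $O$, $o$ and $\asymp$ refer to $G_0\to\infty$. We put
\[
\eps=e^{-G_0^3/3},\qquad P(I)=2\pi(2I)^{-3/2}.
\]

\section{Proof of the main theorem}\label{sec:proof}

Both signs are allowed in \eqref{eq:w}, so after a reflection we may assume $q\wedge p>0$. Let $(r,\alpha)$ be polar coordinates, let $(y,G)$ be their momenta, and put $x=1/r$. Then $H=H_0-V$, where $H_0=\frac12y^2+\frac12G^2x^2-x$ and
\begin{equation}\label{eq:V}
V=x\sum_{j+k\ge2}\beta_j\beta_k\,\mu_{j+k}\Big(\frac wq\Big)^j\Big(\frac{\bar w}{\bar q}\Big)^k,\qquad
\beta_j=\frac{(j-\frac12)!}{\sqrt\pi\,j!},\qquad\mu_n=(1-\mu)\mu^n+\mu(\mu-1)^n.
\end{equation}
For complex $r$ and $\alpha$ we set $q=re^{i\alpha}$ and $\bar q=re^{-i\alpha}$. The series converges for $|q|,|\bar q|\ge4$ and $t$ in a thin complex strip. Writing $\langle\cdot\rangle$ for the mean in time, we put
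\[
\kappa=\tfrac14\mu(1-\mu)\langle|w|^2\rangle>0 .
\]

\subsection{The return map}

In Section \ref{sec:return} we construct a time-periodic symplectic change of variables $\Phi_t=\id+O(x^3)$ on $\{x\le cG_0^{-2},\ |y|\le cG_0^{-1},\ |G|\le2G_0\}$. It changes the Hamiltonian by $O(x^3)$. In the new variables, let $\Sigma=\{y=0,\ x>0\}$ be the apocentre section and let $I$ be minus the Hamiltonian. On $\Sigma$ we have $I\asymp x$. We use there the coordinates $(\sigma,I,g,G)$, where
\[
\sigma=t+P(I)/2,\qquad g=\alpha+\pi
\]
approximate the time and the argument of the next pericentre. Let $\cR$ be the return map to $\Sigma$, and let $\mathcal T(\sigma,I,g,G)=(\sigma+P(I),I,g,G)$.

A small function $S(\sigma,I,g,G)$ \emph{generates} the symplectic map defined by
\begin{equation}\label{eq:gen}
\sigma^+=\sigma+\partial_IS,\qquad I^+=I-\partial_\sigma S,\qquad g^+=g+\partial_GS,\qquad G^+=G-\partial_gS,
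\end{equation}
where the derivatives are taken at $(\sigma,I^+,g,G^+)$. Put
\[
\lambda=e^{|\Im g|},\qquad\varrho=\lambda G_0^{-2}+\lambda^4G_0^{-4},\qquad
\cD=\{|I|<c_0G_0^{-2},\ \lambda<c_0G_0,\ |G-G_0|<c_0G_0\}\subset\mathbb C^3 .
\]
The small constant $c_0$ will be decreased finitely many times, to allow for compositions and Cauchy estimates.

\begin{thm}\label{thm:return}
There are real-analytic functions $S=\sum_{|l|\le50}S_l(I,g,G)e^{il\sigma}$ and $\cJ(I,g,G)$, holomorphic for $(I,g,G)\in\cD$ and $2\pi$-periodic in $g$, with the following properties. Let $\cS$ and $\cS_0$ be the maps generated by $S$ and $S_0$.
\begin{enumerate}
\item[(a)] $S_0=-2\pi\kappa G^{-3}(1+O(\varrho))$, and $|S_l|\le e^{-|l|G_0^3/4}$ for $l\ne0$.
\item[(b)] $\cR=\mathcal T\circ\cS_*$, where $\cS_*$ is $e^{-10G_0^3}$-close to $\cS$ in $C^2$ at the real points with $I,I^+\ge e^{-G_0^3}$. Here $I^+$ may refer to either map.
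\item[(c)] $\cJ=G(1+O(\varrho))$ and $|\cJ\circ\cS_0-\cJ|\le e^{-10G_0^3}$.
\item[(d)] For $e^{-G_0^3}\le I\le G_0^{-10}$, the flow identifies $\Sigma$ with the section associated with $G_0\pm1$. This identification changes $(I,g,G)$ by $O(I^3)$ and $(\sigma,P(I))$ by $O(I^{1/2})$. Its first and second derivatives are at most $e^{CG_0^3}$.
\end{enumerate}
\end{thm}

Thus the pericentre precesses by about $6\pi\kappa G_0^{-4}$ at each return, while $I$ and $\cJ$ hardly change. The next theorem gives the size of their changes, and shows that no linear combination of the two is much smaller.

\begin{thm}\label{thm:kick}
\begin{enumerate}
\item[(a)] $|S_{\pm1}|\le|e^{-G^3/3}|\,e^{CG_0^{3/2}}$ at the points of $\cD$ with $|I|\le G_0^{-10}$ and $|\Im g|\le3$.
\item[(b)] There is a function $\mathbf k=(a,b)$ of $(I,g,G)$, with values in $\mathbb C^2$, such that at real points with $|I|\le G_0^{-11}$
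\[
(I,\cJ)\circ\cS-(I,\cJ)=2\Re(e^{i\sigma}\mathbf k)+O(\eps^{1.4}).
\]
At these points $\mathbf k$ and its first derivatives are at most $e^{-G^3/3+CG_0^{3/2}}$.
\item[(c)] For real $j$ with $|j-G_0|\le2$, the curve $\cJ(0,g,G)=j$ is a graph $G=\mathcal G_j(g)$. Let $\xi\in\mathbb R^2$ be a unit vector, and let $F(g)=(\xi_1a+\xi_2b)(0,g,\mathcal G_j(g))$ on $\mathbb T=\mathbb R/2\pi\mathbb Z$. Then:
\begin{itemize}
\item any $G_0^{-5}$-separated subset of $\mathbb T$ has at most $G_0^{8/5}$ points where $|F|\le\eps e^{-3G_0^2}$;
\item $|F|\ge\frac12\max_{\mathbb T}|F|$ on an interval of length $cG_0^{-8/5}$.
\end{itemize}
\end{enumerate}
\end{thm}

\subsection{Confinement and drift}

Outside the chaotic layer, the angular momentum is confined for a time much longer than the one in Theorem \ref{thm:main}.

\begin{thm}\label{thm:conf}
There is $C_1>0$ with the following property. Suppose that at a time $t_1$ an orbit has $|G-G_0|\le2G_0^{1/2}$, and that either
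\begin{enumerate}
\item[(A)] its osculating eccentricity is at most $1-c_0/4$, or
\item[(B)] it lies on $\Sigma$, with $I\le c_0G_0^{-2}/2$ and $|P'(I)|\eps\le\exp(-C_1G_0^{2.9})$.
\end{enumerate}
Then $|G(t)-G(t_1)|\le CG_0^{0.45}$ for $|t-t_1|\le e^{G_0^3}$.
\end{thm}

The drift takes place just inside the layer. Define $K$ and $I_*=I_*(G_0)$ by
\[
K=\exp(G_0^{5/2}),\qquad|P'(I_*)|\,\eps=K .
\]
Then $I_*\asymp(\eps/K)^{2/5}$ and $P(I_*)\asymp(K/\eps)^{3/5}$. Put $\tau=P(I)$, and regard $\sigma$ and $g$ as real numbers. An \emph{arc} is a $C^2$ map $\gamma:[0,1]\to\Sigma$, written in the coordinates $(\sigma,\tau,g,G)$. A \emph{subarc} is a restriction to a closed interval, reparametrized affinely by $[0,1]$. We write $\osc$ for the oscillation of a function on an arc, and
\[
\Lambda(\gamma)=\max\big(1,\ \|\gamma'\|_\infty,\ \|\gamma''\|_\infty^{1/2}\big).
\]
An arc is \emph{admissible} if
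\begin{equation}\label{eq:adm}
\osc(\sigma-\tau)+G_0^2\le\osc\sigma\le G_0^5,\qquad\osc(g,G)\le\eps^{0.8},\qquad\Lambda\le\exp(G_0^5).
\end{equation}
It is a \emph{$G_0$-arc} if, in addition, $|G-G_0|\le1/10$ and $|\log(I/I_*)|\le1$ on it.

\begin{thm}\label{thm:drift}
For either sign, every $G_0$-arc has a subarc which the flow carries onto a $(G_0\pm1)$-arc. This takes at least one return, and a time at most $\exp(\frac8{15}G_0^3+\frac23G_0^{5/2})$. During this time $|G-G_0|\le1.2$ and $|q|\ge G^2/3$.
\end{thm}

\subsection{Completion of the proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of (i)]
Start with $G_0=\varphi(0)$ and the $G_0$-arc
\[
s\mapsto(\sigma_0+G_0^3s,\ P(I_*)+G_0^3s,\ 0,\ G_0),
\]
where $\sigma_0$ is chosen so that $t=\sigma-\tau/2\in[-G_0^3,0]$. Apply Theorem \ref{thm:drift} repeatedly. Each time, move $G_0$ by one unit towards the value of $\varphi$ at the time of some point of the current arc.

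Suppose that $|G_0-\varphi|\le3/2$ at the start of a stage. While $|\varphi-G_0|\le2$ we have $|\varphi'|\le\exp(-\frac8{15}G_0^3-G_0^{5/2}+CG_0^2)$. Also $\osc t\le G_0^6$ on a $G_0$-arc. Hence $\varphi$ changes by $o(1)$ during the stage. So $|G-\varphi|\le3$ throughout the stage, and $|G_0-\varphi|\le3/2$ holds again at the start of the next one.

We obtain nested compact intervals of initial conditions. A point in their intersection gives the orbit. It is defined for all $t\ge0$, because each stage lasts more than one unit of time.
\end{proof}

\begin{proof}[Proof of (ii)]
While $x\le1/4$ and $G\asymp G_0$, we can use $\alpha$ as independent variable. By \eqref{eq:V},
\begin{equation}\label{eq:binet}
\frac{dG}{d\alpha}=O\Big(\frac x{G_0}\Big),\qquad
\frac{d(Gx)}{d\alpha}=-y+O\Big(\frac{x^2}{G_0}\Big),\qquad
\frac{dy}{d\alpha}=Gx-\frac1G+O\Big(\frac{x^2}{G_0}\Big).
\end{equation}
During one turn, $G$ changes by $O(1/G_0)$. The vector $(Gx,y)$, whose length is $|p|$, stays within $O(1/G_0)$ of a uniform rotation. Since $x>0$, it follows that
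\begin{equation}\label{eq:turn}
x=O(G_0^{-2})\quad\text{and}\quad y=O(G_0^{-1})\quad\text{on every complete turn.}
\end{equation}
Inserting this in \eqref{eq:binet}, we see that $G$ changes by $O(G_0^{-3})$ on such a turn. Moreover the vector $(G^2x-1,Gy)$, whose length is the osculating eccentricity, stays within $O(G_0^{-4})$ of a uniform rotation. In particular the eccentricity is at most $1+O(G_0^{-4})$, and $|q|\ge G^2/3$.

Now follow the segment from $t_0$, in either direction, until $|G-G_0|=G_0^{1/2}$ for the first time. Let $T$ be the time elapsed. We may assume $T\le e^{G_0^3}$. By \eqref{eq:binet} the segment makes many turns, so \eqref{eq:turn} holds on all of it. By Theorem \ref{thm:conf}, neither (A) nor (B) holds at any of its points.

Since (A) fails, the orbit crosses $\Sigma$ once per turn, with $I\le c_0G_0^{-2}/2$. By \eqref{eq:turn}, $r\le CG_0^2+CT/G_0$, so $I\ge e^{-G_0^3}$ at each crossing. Since (B) fails, at each crossing
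\[
P(I)\ge\eps^{-3/5}\exp(-CG_0^{2.9}),\qquad\text{and in particular}\qquad I\le G_0^{-11}.
\]
By Theorems \ref{thm:return}(b) and \ref{thm:kick}(b), one return changes $\cJ$ by at most $\eps\exp(CG_0^{5/2})$. As $\cJ=G+O(1/G_0)$, there are at least $\eps^{-1}\exp(-CG_0^{5/2})$ returns. Each lasts $\frac12(P(I)+P(I^+))+o(1)$. Therefore $T>\eps^{-8/5}\exp(-CG_0^{2.9})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Apply (i) to the solution of $\varphi'=\exp(-\varphi^3/A-\varphi^{5/2})$. This gives (c). With $A=15/8$ and $\varphi(0)=G_1-3$, it gives the upper bound in (a). The lower bound in (a) is (ii), applied backwards from a time at which $G=G_2$.

For (b), let $|q(t_0)|\ge4$, and let $G_0=G(t_0)\ge2G(0)$ be large. Suppose first that $|p(t_0)|\le1$. Going backwards, \eqref{eq:binet} and \eqref{eq:turn} give $x=O(1/G_0)$ until $G$ has changed by $G_0^{1/2}$. So (ii) gives $\log t_0\ge\frac8{15}G_0^3-CG_0^{2.9}$.

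Suppose now that $|p(t_0)|>1$. While $|q|\ge4$, the orbit cannot complete a turn, by \eqref{eq:turn}. Hence $|p|\ge1/2$ and $G=G_0+o(1)$, and
\[
\frac{d^2}{dt^2}\frac{r^2}2=|p|^2+O(x)\ge\frac{Gx}2+O(x)>0 .
\]
So $r$ increases forever in one direction of time, and $G=G_0+o(1)$ in that direction. This is not the past, since $G_0\ge2G(0)$. Thus $G$ is bounded on $[t_0,\infty)$, and (b) is trivial.
\end{proof}

\section{The generating function of the return map}\label{sec:return}

We prove Theorem \ref{thm:return}. We call a quantity \emph{negligible} if it is $O(e^{-20G_0^3})$. The relative size of the perturbation is
\[
\eta=\lambda^2G_0^{-4}\le G_0^{-2}.
\]
Displacements in $(\sigma,I,g,G)$ are measured in the norm
\begin{equation}\label{eq:norm}
\max\big(G_0^{-3}|\sigma|,\ G_0^2|I|,\ |g|,\ G_0^{-1}|G|\big).
\end{equation}

\subsection{A normal form at infinity}

In the variables $(x,y,\alpha,G)$ the vector field is holomorphic at $x=0$. Its Keplerian part is $\dot x=-x^2y$, $\dot y=G^2x^3-x^2$, $\dot\alpha=Gx^2$. We apply Lemma \ref{lem:av} with
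\[
D=\{x=y=0,\ e^{|\Im\alpha|}\le\lambda,\ |G|\le2G_0\}\qquad\text{and weights}\qquad(\delta^2G_0^{-2},\ \delta G_0^{-1},\ 1,\ G_0),
\]
for $1\le\lambda\le G_0$. We can take $\nu=C\delta^3G_0^{-3}$, with $C$ independent of $\delta$, and $\nu'=O(G_0^{-3}\eta)$. The resulting change $\Phi_t$ is the same for all $\lambda$. It is $O(G_0^{-3}\eta)$-close to the identity in the weighted norm.

The holomorphic functions divisible by $x^3$ are stable under Poisson brackets with each other and with $H_0$. Hence all the Hamiltonians which generate $\Phi_t$ are divisible by $x^3$, and so is $\Phi_t-\id$. Fix $\delta$ small enough. By Schwarz's lemma, the new Hamiltonian is $H_0-W-R$, where $W$ is independent of $t$ and
\begin{equation}\label{eq:nf}
|W-\langle V\rangle|\le CG_0^{-3}\lambda^2|x|^3,\qquad|R|\le e^{-1000G_0^3}|x|^3 .
\end{equation}
These bounds hold for $t$ in a complex strip. In the same way $\Phi_t-\id=O(x^3)$ at real points.

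\subsection{The true anomaly as time}

Let $I$ be the momentum conjugate to $t$. Define $\Gamma$ by $\frac12y^2+\frac12\Gamma^2x^2-x+I=0$, and put $\mathfrak e=\sqrt{1-2I\Gamma^2}$. Define $f,g,\sigma$ by
\[
x=\frac{1+\mathfrak e\cos f}{\Gamma^2},\quad y=\frac{\mathfrak e\sin f}{\Gamma},\quad\alpha=g+f,\quad t=\sigma+u,\quad u(f,I,\Gamma)=\int_0^f\frac{\Gamma^3\,df'}{(1+\mathfrak e\cos f')^2}.
\]
The generating function $\int y\,dr+It$ shows that, up to an exact form,
\begin{equation}\label{eq:PC}
y\,dr+G\,d\alpha+I\,dt=I\,d\sigma+G\,dg-(\Gamma-G)\,df .
\end{equation}
Consider a Hamiltonian $H_0-W'$ with $W'=O(\lambda^2x^3)$. The level $H_0-W'+I=0$ is given by $\Gamma^2=G^2-2W'/x^2$. So, with $f$ as time, the variables $(\sigma,I,g,G)$ follow the Hamiltonian
\begin{equation}\label{eq:K}
\cK[W']=\Gamma-G=-\frac{W'}{Gx^2}\Big|_{\Gamma=G}+O(G_0\eta^2).
\end{equation}
If $W'$ does not depend on $t$, then $\cK[W']$ does not depend on $\sigma$ and is holomorphic across $I=0$. Its vector field is then $O(\eta)$ in the norm \eqref{eq:norm}. This applies to $\cK[W]$ for $|f\pm\pi|\le\delta/4$, and to $\cK[\langle V\rangle]$ for all $f\in[-\pi,\pi]$.

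At $f=-\pi$, in the new variables, $(\sigma,I,g,G)$ are the coordinates of $\Sigma$. Let $\cS_*$ be the map induced by the true flow from $f=-\pi$ to $f=\pi$, both taken in the new variables. Since $u(\pm\pi,I,\Gamma)=\pm P(I)/2$, we have $\cR=\mathcal T\circ\cS_*$.

\subsection{The passage through the pericentre}

We now replace $\cS_*$ by a map which is holomorphic on a large domain. Put $T_0=u(\pi-\delta/8,0,G_0)$. This is a large constant times $G_0^3$.

Let $|\sigma|<2G_0^3$ and $(I,g,G)\in\cD$. Start from this point at $f=\pm\pi$, and follow the flow of $\cK[W]$ up to the complex value of $f$, near $\pm(\pi-\delta/8)$, at which $t=\pm T_0$. Then apply $\Phi_{\pm T_0}$. This defines two symplectic maps $\Psi^\pm$ into the original phase space.

We describe a state at time $t$ by its Kepler elements $(u,E,g,G)$. Here $E=H_0$, $u$ is the time since the osculating pericentre, and $g$ is the argument of that pericentre. The quantities $(t-u,-E,g,G)$ are constant for the Kepler flow. In terms of them, $\Psi^\pm=\id+O(\eta)$. Let $\phi$ be the true flow, \emph{in real time}, from $-T_0$ to $T_0$, and put
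\begin{equation}\label{eq:Shat}
\widehat\cS=(\Psi^+)^{-1}\circ\phi\circ\Psi^- .
\end{equation}

\begin{lem}\label{lem:pass}
The map $\widehat\cS$ is holomorphic for $|\Re\sigma|<G_0^3$, $|\Im\sigma|<0.3G_0^3$ and $(I,g,G)\in\cD$. Moreover:
\begin{enumerate}
\item[(1)] $\widehat\cS-\id$ is the Hamiltonian vector field of $-2\pi\kappa G^{-3}$, up to $O(G_0^{-4}\varrho)$.
\item[(2)] $\widehat\cS-\id$ is $2\pi$-periodic in $g$. It is $2\pi$-periodic in $\sigma$ up to a negligible error.
\item[(3)] $\widehat\cS-\cS_*$ is negligible in $C^2$ at the real points with $I,I^+\ge\frac12e^{-G_0^3}$.
\end{enumerate}
\end{lem}

\begin{proof}
The Kepler parabola is singular only at $u=\pm iG^3/3$; see Appendix \ref{app:kepler}. So, for small $c_0$, the Kepler orbits under consideration have $|r|\asymp G_0^2$ and $|\Im(\alpha-g)|\le C$ for $|t|\le T_0$. By \eqref{eq:V} and Cauchy estimates, the Kepler constants move with speed $O(G_0^{-3}\eta)$. Thus $\widehat\cS$ is well defined.

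Repeat the construction with $\langle V\rangle$ in place of both $V$ and $W$, and with $\Phi_t=\id$. By \eqref{eq:nf} and the bound on $\Phi_t$, this changes $\Psi^\pm$ by $O(G_0^{-3}\eta)$. It changes $\phi$ by the same amount. To see this, integrate the term $V-\langle V\rangle$ by parts once in $t$, using that the Kepler orbit varies on the time scale $G_0^3$, and apply Gronwall's inequality.

The modified map is the flow of $\cK[\langle V\rangle]$ from $-\pi$ to $\pi$. This is clear at real points with $I>0$, and it extends by analytic continuation. By \eqref{eq:K}, $\widehat\cS-\id$ is therefore the Hamiltonian vector field of
\[
L=-\int_{-\pi}^{\pi}\frac{\langle V\rangle}{Gx^2}\Big|_{\Gamma=G}\,df,
\]
up to an error $O(\eta^2+G_0^{-3}\eta)=O(G_0^{-4}\varrho)$.

The terms of \eqref{eq:V} with $j+k=n$ contribute to the integrand $x^{n-1}$ times harmonics $e^{im(g+f)}$ with $|m|\le n$ and $m\equiv n\pmod2$. As $x^{n-1}$ is a trigonometric polynomial of degree $n-1$ in $f$, only those with $|m|\le n-2$ survive the integration. For $n=2$ we get exactly $-2\pi\kappa G^{-3}$. For $n\ge3$ we get at most $G_0^{-3}(C\lambda G_0^{-2})^{n-2}$. This proves (1).

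Periodicity in $g$ is clear. Replacing $\sigma$ by $\sigma+2\pi$ amounts to replacing $\pm T_0$ by $\pm T_0-2\pi$ in the construction. On these two time intervals of length $2\pi$, the true flow and the flow of $H_0-W$, conjugated by $\Phi_t$, differ only through $R$. This proves (2).

At real points with $0<I\le G_0^{-2}$, the derivatives of $u$ of order at most three are $O(I^{-10})$. By \eqref{eq:nf}, $\cK[W+R]-\cK[W]$ is then $O(e^{-900G_0^3})$ in $C^3$ for $I\ge\frac14e^{-G_0^3}$. Since $I$ is constant under $\cK[W]$, the two flows are negligibly close on both outer pieces of the orbit. This proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:return}}

By Lemma \ref{lem:pass}(1), $\widehat\cS$ has a generating function $\widehat S$ for $|\Im\sigma|\le0.29G_0^3$. By (2), its increments under $g\mapsto g+2\pi$ and $\sigma\mapsto\sigma+2\pi$ are constant, the second one up to a negligible error. Up to sign, these constants are the changes of $\oint(I\,d\sigma+G\,dg)$ along the two basic loops.

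The true map $\cS_*$ preserves these integrals. This follows from the invariance of the Poincar\'e--Cartan integral \eqref{eq:PC}, since $\Phi_t$ is generated by Hamiltonians periodic in $\alpha$ and $t$. By (3), both constants are negligible. We subtract a negligible multiple of $g$ to make $\widehat S$ periodic in $g$. With a suitable additive constant, (1) gives $\widehat S=-2\pi\kappa G^{-3}(1+O(\varrho))$.

Put $S_l=\frac1{2\pi}\int_0^{2\pi}\widehat Se^{-il\sigma}d\sigma$. For $l\ne0$, move the path to $|\Im\sigma|=G_0^3/4$. The vertical sides almost cancel, and we get
\[
|S_l|\le CG_0^{-3}e^{-|l|G_0^3/4}+Ce^{-20G_0^3}/|l| .
\]
This proves (a). By Parseval's identity, $\widehat S-S$ is $O(e^{-12G_0^3})$ in $L^2(0,2\pi)$. The same argument applies to the derivatives of $\widehat S$ of order at most four. So $\widehat S-S=O(e^{-11G_0^3})$ in $C^3$ for $\sigma\in[0,2\pi]$. With (3), this proves (b).

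For (c), regard $I$ as a parameter. The maps generated by $sS_0$, $0\le s\le1$, form a Hamiltonian isotopy in $(g,G)$. Its vector field is $O(G_0^{-4})$ for the weights $(1,cG_0)$, and it differs from that of $S_0$ by $O(G_0^{-8})$. Extend it periodically in $s$ and apply Lemma \ref{lem:av} with $\nu=CG_0^{-4}$. The autonomous Hamiltonian, read in the original variables at $s=0$, is a function $\mathcal N=S_0+O(G_0^{-6})$. It satisfies $\mathcal N\circ\cS_0-\mathcal N=O(e^{-cG_0^4})$. We take $\cJ=(-\mathcal N/2\pi\kappa)^{-1/3}$.

For (d), the two systems of variables, and the two Hamiltonians, differ by $O(x^3)$, and $x\asymp I$. Since $\dot y=-x^2(1+o(1))$, the flow joins the two sections in time $O(I)$. In this time $I$, $\alpha$ and $G$ change by $O(I^3)$. Hence $P(I)$ changes by $O(I^{1/2})$. By the implicit function theorem, the derivatives are bounded by a power of $1/I$. \qed

\section{Asymptotic analysis of the first harmonic}\label{sec:harm}

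We prove Theorem \ref{thm:kick}. Define
\begin{equation}\label{eq:a}
a(I,g,G)=\frac1{2\pi}\int_0^{2\pi}\big(I\circ\widehat\cS-I\big)e^{-i\sigma}\,d\sigma .
\end{equation}
We estimate $a$ by moving the path down, until the orbits pass close to the singularity $u=iG^3/3$.

We use the canonical elements $X=(v,E,\gamma,G)$ of Lemma \ref{lem:kepler}. At $E=0$ they satisfy $v=u-iG^3/3$ and $\gamma=g$. The equations of motion are
\begin{equation}\label{eq:X}
\dot v=1-\partial_EV,\qquad\dot E=\partial_vV,\qquad\dot\gamma=-\partial_GV,\qquad\dot G=\partial_\gamma V .
\end{equation}
At distance $d$ from the singularity we use the norm
\[
\|X\|_d=\max\big(|v|/d,\ d|E|/G_0,\ |\gamma|,\ |G|/G_0\big).
\]
For $d\asymp G_0^3$ it is equivalent to \eqref{eq:norm}.

In this section $\Im g\le5$, so that $|e^{ig}|\asymp\lambda$. Consider one of the balls of Lemma \ref{lem:kepler}, with $\lambda d/G_0$ larger than a suitable constant. There \eqref{eq:V} gives $|V|\le C|r|^{-1}(|q|^{-2}+|\bar q|^{-2})$, and hence
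\[
|V|\le C\cV(d),\qquad\cV(d)=G_0^{3/2}\lambda^{-2}d^{-5/2}+G_0^{-5/2}d^{-1/2}.
\]
By Cauchy estimates, on the ball of half the radius,
\begin{equation}\label{eq:lip}
\text{the perturbation in \eqref{eq:X} and its Lipschitz constant are }O(\cV(d)/G_0)\text{ in }\|\cdot\|_d .
\end{equation}

\subsection{The upper bound}

\begin{prop}\label{prop:upper}
At the points of $\cD$ with $|I|\le2G_0^{-10}$ and $\Im g\le5$ we have $|a|\le|e^{-G^3/3}|\,e^{G_0^{3/2}}$.
\end{prop}

\begin{proof}
Let $0\le\Re\sigma\le2\pi$ and $0\le-\Im\sigma\le\Re G^3/3-G_0^{3/2}$. We compare the orbit of $\Psi^-(\sigma,I,g,G)$ with the parabola $(t-\sigma-iG^3/3,0,g,G)$. On this parabola $d=|v|\ge G_0^{3/2}$. At $t=-T_0$ the two differ by $O(G_0^{-2})$ in $\|\cdot\|_{T_0}$. Over $[-T_0,T_0]$ we have
\[
\int\frac{\cV d}{G_0}\,dt=O(G_0),\qquad\int\frac{\cV}{d}\,dt=O(G_0^{-9/4}),\qquad\int\frac{\cV}{G_0}\,dt=O(G_0^{-7/4}).
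\]
By \eqref{eq:lip}, these three quantities bound the deviations of $v$, of $E$, and of $(\gamma,G/G_0)$, respectively. So the orbit stays in the balls up to $t=T_0$, and it ends in the range of $\Psi^+$. Hence \eqref{eq:Shat} is holomorphic on this rectangle, and $I\circ\widehat\cS-I=O(G_0^{-9/4})$ there.

The total variation of $\log d$ along the orbit is $O(\log G_0)$. By \eqref{eq:lip} and Gronwall's inequality, the Lipschitz constant of $\phi$ is therefore at most a power of $G_0$. So the proof of Lemma \ref{lem:pass}(2) applies, and the vertical sides of the rectangle cancel up to a negligible error. It remains to move the path in \eqref{eq:a} to the bottom side.
\end{proof}

\subsection{An asymptotic formula for complex $g$}

Consider the entire function
\begin{equation}\label{eq:F}
\cF(s)=\Big\langle\big((1-\mu)e^{\mu sw}+\mu e^{-(1-\mu)sw}\big)e^{-it}\Big\rangle=\sum_{j\ge2}\mu_j\langle w^je^{-it}\rangle\frac{s^j}{j!}.
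\end{equation}

\begin{prop}\label{prop:asym}
Let $s=Ge^{-ig}$ range over a fixed compact disc in $\{|s|>2/c_0\}$, and let $|G-G_0|<c_0G_0$. Then, uniformly,
\[
a(0,g,G)=e^{-G^3/3+\Theta(g,G)}\big(\cF(s)+o(1)\big),
\]
where $\Theta$ is holomorphic and $\Theta=O(G_0)$.
\end{prop}

\begin{proof}
Now $\lambda\asymp G_0$, so $\cV(d)\asymp G_0^{-1/2}d^{-5/2}+G_0^{-5/2}d^{-1/2}$. Put
\[
d_1=\tfrac32\log G_0+\log\log G_0,\qquad\theta=G_0^{-3/2}d_1^{-3/2},
\]
and let $v_0$ range over the convex set
\[
\Omega=\{d_1-1\le-\Im v_0\le0.4G_0^3,\ |\Re v_0|\le|\Im v_0|\}.
\]
Write $X^0(t)=(v_0+t,0,g,G)$ and $d(t)=|v_0|+|t|\asymp|v_0+t|$. For $|t|\le T_0$,
\begin{equation}\label{eq:ints}
\int_{-T_0}^{T_0}\frac{\cV}{G_0}\,dt'\le C\theta,\qquad\frac{\cV(d(t))\,d(t)}{G_0}\le C\theta,\qquad\int_{|t'|\ge|t|}\frac{\cV}{d}\,dt'\le C\cV(d(t)).
\end{equation}

\emph{Step 1: the Melnikov function.} Put
\[
m(t)=\int_{-\infty}^t\partial_vV(X^0(t'),t')\,dt',\qquad\cM(v_0)=m(+\infty).
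\]
On the parabola, for $|v|\ge T_0/2$, we have $|r|\asymp|v|^{2/3}$ and $\partial_vV=O(G_0^2|v|^{-3})$. So the range $|t'|\ge T_0$ contributes $O(G_0^{-4})$. By \eqref{eq:ints},
\begin{equation}\label{eq:m}
|m(t)|\le C\cV(d(t))+|\cM(v_0)|\qquad\text{for }|t|\le T_0.
\end{equation}

For a large constant $d_0$, the function $\cM$ is holomorphic and $O(G_0^{-1/2})$ on the strip $d_0\le-\Im v_0\le G_0^3/2$. It is $2\pi$-periodic, and
\[
\cM=\sum_l\cM_le^{-ilv_0},\qquad\cM_l=\int_{\Im v=-d_0}\partial_v\langle Ve^{-ilt}\rangle\,e^{ilv}\,dv .
\]
In particular $\cM_0=0$. Estimating the other coefficients on the two edges of the strip, we get on $\Omega$
\begin{equation}\label{eq:M}
\cM(v_0)=\cM_1e^{-iv_0}+O(G_0^{-3}),\qquad|\cM(v_0)|\le CG_0^{-1/2}e^{-d_1}=\frac{C}{G_0^2\log G_0}.
\end{equation}

For fixed $v$, Lemma \ref{lem:kepler} gives $q\to iv/s$, $\bar q\to\infty$ and $r\sim(2iGv)^{1/2}$. By \eqref{eq:V},
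\[
(2G)^{1/2}\langle Ve^{-it}\rangle\longrightarrow\sum_{j\ge2}\beta_j\mu_j\langle w^je^{-it}\rangle\,s^j(iv)^{-j-1/2}.
\]
On the line $\Im v=-d_0$ we have $G_0^{1/2}\partial_vV=O(|v|^{-3/2})$, so we can pass to the limit in $\cM_1$. We integrate by parts and use Hankel's formula
\[
\int_{\Im v=-d_0}(iv)^{-j-1/2}e^{iv}\,dv=\frac{2\pi}{(j-\frac12)!}.
\]
The result is
\begin{equation}\label{eq:M1}
(2G)^{1/2}\cM_1=-2i\sqrt\pi\,\cF(s)+o(1).
\end{equation}

\emph{Step 2: the incoming half.} The perturbation shifts $v$ by $O(G_0)$, which is much more than $d_1$. So we prescribe $v(0)=v_0$ and solve for $\sigma$.

The curve $\sigma\mapsto\Psi^-(\sigma,0,g,G)$ is $O(G_0^{-2})$-close in $\|\cdot\|_{T_0}$ to the line $(-T_0-\sigma-iG^3/3,0,g,G)$. By Cauchy estimates it is a graph over $v$, with slope $O(G_0^{-2})$ in this norm. We look for a solution of \eqref{eq:X} on $[-T_0,0]$ which starts on this graph and has $v(0)=v_0$. Integrate the equation for $v$ from $0$, and the other three from $-T_0$.

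Since $d(t)$ decreases on $[-T_0,0]$, \eqref{eq:lip} and \eqref{eq:ints} show that the resulting operator is an $O(\theta)$-contraction near $X^0$ for the norm $\sup_t\|\cdot\|_{d(t)}$. It moves $X^0$ by $O(\theta)$. Its fixed point depends holomorphically on $(v_0,g,G)$, and
\[
\|X(t)-X^0(t)\|_{d(t)}\le C\theta .
\]
As $\int\cV d/G_0\,dt=O(G_0)$, the corresponding value of $\sigma$ satisfies
\begin{equation}\label{eq:sigma}
\sigma(v_0)=-v_0-iG^3/3+O(G_0).
\end{equation}

Next consider the variational equation in the norms $d(t)\|\cdot\|_{d(t)}$. These do not increase with $t\le0$. At $t=-T_0$ we have $\partial_\sigma X=(-1,0,0,0)+O(G_0^{-2})$ in this norm. By \eqref{eq:lip} and Gronwall's inequality, $\partial_\sigma v(0)=-1+O(\theta)$. Hence
\begin{equation}\label{eq:dsigma}
\sigma'(v_0)=-1+O(\theta)\qquad\text{on }\Omega .
\end{equation}

\emph{Step 3: the outgoing half.} Continue the solution to $t>0$. While it stays in the balls, \eqref{eq:lip} and \eqref{eq:ints} give $\|X-X^0\|_d\le C\theta+d|E|/G_0$. By Step 2 this also holds for $t\le0$. Put $e(t)=E(t)-m(t)$. By \eqref{eq:lip}, \eqref{eq:ints} and \eqref{eq:m},
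\[
|\dot e|\le C\theta\frac{\cV}{d}+C\frac{\cV}{G_0}\big(|\cM|+|e|\big),\qquad e(-T_0)=O(G_0^{-4}).
\]
Gronwall's inequality yields $|e|\le C(\theta\cV(d_1)+\theta|\cM|+G_0^{-4})\le CG_0^{-2}d_1^{-4}$. With \eqref{eq:m} and \eqref{eq:M}, this gives $d|E|/G_0=o(1)$. So the solution does stay in the balls up to $T_0$, and it ends in the range of $\Psi^+$. There $I^+=-E(T_0)+O(G_0^{-4})$. We conclude that
\begin{equation}\label{eq:kickasym}
I\circ\widehat\cS(\sigma(v_0),0,g,G)=-\cM_1e^{-iv_0}+O(G_0^{-2}d_1^{-4}).
\end{equation}

\emph{Step 4: the Fourier coefficient.} Put $\sigma_1=\sigma(-id_1)$. By \eqref{eq:sigma} and \eqref{eq:dsigma}, $\sigma(\Omega)$ contains the rectangle between the segment $\sigma_1+[0,2\pi]$ and the real axis. As in Proposition \ref{prop:upper}, we can move the path in \eqref{eq:a} to this segment with a negligible error.

On the segment, $v_0=-id_1-(\sigma-\sigma_1)+o(1)$. The error in \eqref{eq:kickasym} is $o(G_0^{-1/2}e^{-d_1})$. Therefore
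\[
a(0,g,G)=-e^{-d_1-i\sigma_1}\big(\cM_1+o(G_0^{-1/2})\big).
\]
By \eqref{eq:sigma}, $-d_1-i\sigma_1=-G^3/3+O(G_0)$. The proposition follows from \eqref{eq:M1}.
\end{proof}

The next lemma is the only place where $\zeta>0$ is used.

\begin{lem}\label{lem:zeros}
The function $\cF$ is not identically zero, and it has infinitely many zeros.
\end{lem}

\begin{proof}
Write $\cF(s)=(1-\mu)\cF_1(\mu s)+\mu\cF_1(-(1-\mu)s)$, with $\cF_1(s)=\langle e^{sw-it}\rangle$. By \eqref{eq:w}, $w=-\zeta+\zeta\cos(\psi-i\vartheta)$ for a real $\vartheta$ with $\cosh\vartheta=1/\zeta$. Use $\psi$ as variable of integration, and move the path to $\psi=\omega+i\vartheta$. This gives
\[
\cF_1(s)=\frac1{2\pi}\int_0^{2\pi}e^{s\zeta(\cos\omega-1)}\,e^{-i(\psi-\zeta\sin\psi)}(1-\zeta\cos\psi)\,d\omega .
\]
At $\omega=\pi$ the last factor equals $2$. By Laplace's method, $|\cF_1(s)|\to\infty$ as $s\to-\infty$. Also $\cF_1$ is bounded as $s\to+\infty$. Hence $\cF\not\equiv0$.

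By the Riemann--Lebesgue lemma in the variable $\cos\omega$, $\cF(iy)\to0$ as $y\to\pm\infty$. The function $\cF$ has exponential type. If it had finitely many zeros, Hadamard's theorem would give $\cF=Q(s)e^{ks}$ with a nonzero polynomial $Q$. Then $\cF(iy)\cF(-iy)=Q(iy)Q(-iy)$ would not tend to zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kick}}

\emph{Parts (a) and (b).} By Theorem \ref{thm:return}(a), for $|\Im\sigma|\le1$ the difference $\cS-\cS_0$ consists of terms linear in $S_{\pm1}e^{\pm i\sigma}$ and their derivatives, and a remainder $O(\eps^{1.45})$. In particular
\[
a=-iS_1(I,g,G\circ\cS_0)+O(\eps^{1.45}),\qquad G\circ\cS_0=G+O(G_0^{-3}).
\]
Proposition \ref{prop:upper} now gives (a) for $S_1$. The bound for $S_{-1}$ follows because $S$ is real-analytic.

Let $\Delta I$ and $\Delta\cJ$ be the changes of $I$ and $\cJ$ under $\cS$. By Theorem \ref{thm:return}(c), both are $O(\eps^{0.74})$, and up to $O(\eps^{1.44})$ they contain only the harmonics $e^{\pm i\sigma}$. Since $\cS$ is symplectic and $\{I,\cJ\}=0$, we have $\{I+\Delta I,\cJ+\Delta\cJ\}=0$. That is,
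\[
\partial_\sigma\Delta\cJ=\big(\partial_I\cJ\,\partial_\sigma+\partial_G\cJ\,\partial_g-\partial_g\cJ\,\partial_G\big)\Delta I+O(\eps^{1.45}).
\]
So the formula in (b) holds with
\begin{equation}\label{eq:b}
b=\partial_I\cJ\,a-i\big(\partial_G\cJ\,\partial_ga-\partial_g\cJ\,\partial_Ga\big).
\end{equation}
The bounds in (b) follow from Proposition \ref{prop:upper} and Cauchy estimates, with radius $G_0^{-2}$ in $G$.

\emph{Part (c).} Fix $c_1\ll c_0$. By Theorem \ref{thm:return}(c) and Rouch\'e's theorem, for $\lambda\le c_1G_0$ the equation $\cJ(0,g,G)=j$ has a unique solution $\mathcal G_j(g)=j(1+O(\varrho))$. It is holomorphic and periodic, and $\partial_G\cJ=1+O(\varrho)$ on its graph. Put $A(g)=a(0,g,\mathcal G_j(g))$. By \eqref{eq:b},
\begin{equation}\label{eq:FA}
F=(\xi_1+\xi_2\,\partial_I\cJ)\,A-i\xi_2\,\partial_G\cJ\,A' .
\end{equation}

By Lemma \ref{lem:zeros}, we can fix a zero $s_0$ of $\cF$ with $|s_0|\ge e^4/c_1$. Define $g_0$ by $je^{-ig_0}=s_0$, and put $s(g)=\mathcal G_j(g)e^{-ig}$. For $|g-g_0|\le1$ we have $i\log(s(g)/s_0)=g-g_0+O(c_1^4)$. So $s$ maps the disc $|g-g_0|\le1/2$ univalently onto a set containing a fixed neighbourhood of $s_0$.

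Let $\mathcal C$ be the preimage of a small fixed circle around $s_0$ on which $\cF\ne0$. By Proposition \ref{prop:asym} and Rouch\'e's theorem, $A$ has $n\ge1$ zeros inside $\mathcal C$, and
\[
|e^{\mathcal G_j^3/3}A|\ge e^{-CG_0}\qquad\text{on }\mathcal C .
\]
Put $\widehat F=e^{\mathcal G_j^3/3}F$. By Proposition \ref{prop:upper}, $|\widehat F|\le e^{CG_0^{3/2}}$ on the strip $\Im g_0-2\le\Im g\le4$, for every $\xi$. Divide \eqref{eq:FA} by $A\,\partial_G\cJ$ and integrate over $\mathcal C$. The first term on the right is holomorphic, so
\[
2\pi n\,\xi_2=\oint_{\mathcal C}\frac{F\,dg}{A\,\partial_G\cJ},\qquad\text{and hence}\qquad\max_{\mathcal C}|\widehat F|\ge|\xi_2|e^{-CG_0}.
\]
On the other hand $|\widehat F|\ge|\xi_1|e^{-CG_0}-|\xi_2|e^{CG_0^{3/2}}$ on $\mathcal C$. Together, these two bounds give $\max_{\mathcal C}|\widehat F|\ge e^{-CG_0^{3/2}}$ for every unit vector $\xi$.

By the three circles theorem, $\log\max_{\Im g=y}|\widehat F|$ is a convex function of $y$. It is at most $CG_0^{3/2}$ at $\Im g_0-2$, and at least $-CG_0^{3/2}$ at a point within $1/2$ of $\Im g_0$. Since $|\Im g_0|\le\log G_0$, it is at least $-CG_0^{3/2}\log G_0$ at $y=0$. For $|\Im g|\le3$ we have $\mathcal G_j^3=j^3+O(G_0)$. Thus
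\begin{equation}\label{eq:twosided}
\max_{\mathbb T}|F|\ge e^{-j^3/3-CG_0^{3/2}\log G_0},\qquad\max_{|\Im g|\le3}|F|\le e^{-j^3/3+CG_0^{3/2}}.
\end{equation}

Take $2m+1$ points $g_k\in\mathbb T$ which are $G_0^{-5}$-separated, and put $\Pi(g)=\prod_k\sin\frac{g-g_k}2$. The error of trigonometric interpolation at these points is
\[
\frac1{4\pi i}\oint\frac{\Pi(g)}{\Pi(g')}\,\frac{F(g')\,dg'}{\sin\frac{g'-g}2},
\]
where the integral is over the boundary of $\{|\Im g'|\le3\}$ in $\mathbb C/2\pi\mathbb Z$. Since $\sinh(3/2)>2$, Lagrange's formula gives
\[
\max_{\mathbb T}|F|\le G_0^{Cm}\max_k|F(g_k)|+C4^{-m}\max_{|\Im g|\le3}|F| .
\]
Now $\eps e^{-3G_0^2}\le e^{-j^3/3-G_0^2/2}$. If $|F|\le\eps e^{-3G_0^2}$ held at more than $G_0^{8/5}$ separated points, this inequality with $m\asymp G_0^{8/5}$ would contradict \eqref{eq:twosided}. This proves the first claim of (c).

By \eqref{eq:twosided}, the Fourier sum of $F$ of order $G_0^{8/5}$ approximates $F$ on $\mathbb T$ up to $o(\max_{\mathbb T}|F|)$. Bernstein's inequality for this sum gives the second claim. \qed

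\section{Confinement outside the chaotic layer}\label{sec:conf}

We prove Theorem \ref{thm:conf}. Put
\[
h=G_0^{2.9},\qquad Q=G_0^{0.15}.
\]
In both cases (A) and (B) we use three kinds of variables: a phase $\theta$, the period $\tau$ of the massless body, and a pair $z\in\mathbb R^2$ of secular variables. Let $\tau_1$ be the initial value of $\tau$. Let $\mathcal Z$ be the circle, possibly reduced to a point, on which $G(\tau_1,z)$ takes its initial value.

\subsection{Resonant frames}

Let $\tau_*=2\pi m/n$ in lowest terms, with $|\tau_*-\tau_1|\le1$. We shall describe the motion by a vector field $X$, in a time $s$ which counts revolutions. It will be holomorphic for
\[
|\Im\theta|\le h,\qquad|\tau-\tau_*|\le2,\qquad\operatorname{dist}(z,\mathcal Z)\le G_0^{-0.1},
\]
and it will have the following properties.
\begin{enumerate}
\item[(F1)] $X$ is Hamiltonian for a form $\beta(\tau)\,d\tau\wedge d\theta+dz_2\wedge dz_1$, with $0\ne\beta=O(G_0^{-6})$. The Hamiltonian is single valued in $z$, periodic in $\theta$, and $n$-periodic in $s$. It is invariant under a translation $(\theta,s)\mapsto(\theta+2\pi/n,s+s_0)$.
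\item[(F2)] $X_\theta=O(|\tau-\tau_*|+G_0^{-1})$, $X_\tau=O(G_0^{-1})$ and $X_z=O(G_0^{-4})$.
\item[(F3)] The mean of $X_z$ over $(\theta,s)$ is the Hamiltonian vector field in $z$ of $-2\pi\kappa G_0^{-1}G^{-3}$, up to $O(G_0^{-5})$.
\end{enumerate}

\emph{Case (A).} Use Poincar\'e variables $(L,\ell,z)$. Here $L^2$ is the semimajor axis, $\ell$ is the mean longitude, and $z$ is scaled so that $G=L-G_0(z_1^2+z_2^2)/2$. The symplectic form is $dL\wedge d\ell+G_0\,dz_2\wedge dz_1$, and $H=-1/(2L^2)-V$.

The eccentricity is bounded away from $1$, so $L\asymp G_0$. Also $V$ is holomorphic and $O(G_0^{-6})$ on a complex neighbourhood of fixed size in $(L/G_0,\ell,z)$. By \eqref{eq:V}, its mean over $(\ell,t)$ is $\kappa L^{-3}G^{-3}+O(G_0^{-8})$. Put
\[
\tau=2\pi L^3,\qquad\theta=t-\tau_*\ell/2\pi,\qquad s=t/\tau_* .
\]
Then $d\theta/ds=\tau_*(1-\tau_*/\tau)+O(G_0^{-1})$, and (F2) and (F3) follow from Cauchy estimates. The system is invariant under the translations of $(\theta,s)$ by $(\tau_*,0)$ and by $(2\pi,2\pi/\tau_*)$. This gives (F1), after dividing the form by $G_0$.

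\emph{Case (B).} Put $\tau=P(I)$ and $z=(g,G/G_0)$. We suspend $\mathcal T\circ\cS$. For $0\le s\le\frac12$ we follow the Hamiltonian isotopy generated by $2sS$. For $\frac12\le s\le1$ we let $d\sigma/ds=2\tau$. We extend this periodically in $s$. Put $\theta=\sigma-\tau_*\chi(s)$, where $\chi'=0$ on the first half of each period and $\chi'=2$ on the second.

The system is invariant under the translations of $(\theta,s)$ by $(2\pi,0)$ and by $(-\tau_*,1)$. This gives (F1). Theorem \ref{thm:return}(a) gives (F3) and the bounds on $X_\theta$ and $X_z$. Moreover
\[
|X_\tau|\le C|P'(I)|\,e^{Ch}\max_{l\ne0}\sup|S_l| .
\]
If $I\ge G_0^{-11}$, this is exponentially small by Theorem \ref{thm:return}(a). Otherwise Theorem \ref{thm:kick}(a) bounds it by $|P'(I)|\eps e^{Ch}$, because $|G-G_0|\le CG_0^{0.9}$ on our domain. So (F2) holds if $C_1$ is large enough.

In case (B) we have $I\ge\eps^{2/5}$. By Theorem \ref{thm:return}(b), the true returns follow $X$ up to jumps $O(e^{-7G_0^3})$ at integer times. In both cases it suffices to consider $|s|\le e^{G_0^3}$, with $s$ measured from the initial point.

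\subsection{The normal form}

\begin{lem}\label{lem:res}
Let $n\le2Q^2$ and $\rho=100/(nQ)$. On the real set
\[
|\tau-\tau_*|\le2\rho,\qquad\operatorname{dist}(z,\mathcal Z)\le G_0^{-0.1}/4,
\]
there is a change of variables which moves $\tau$ by $o(\rho)$ and $z$ by $O(nG_0^{-4})$, and transforms $X$ into $Z+O(\exp(-cG_0^{3.05}))$. The field $Z$ is autonomous and Hamiltonian, with a Hamiltonian periodic in $\theta$. It satisfies
\[
Z_\theta=O(\rho),\qquad Z_\tau=O(e^{-cnh}),
\]
and $Z_z$ differs from the Hamiltonian field in (F3) by $O(n^2QG_0^{-5})$.
\end{lem}

\begin{proof}
Note that $\rho\ge G_0^{-0.45}$. We apply Lemma \ref{lem:av} twice, with period $n$.

The first time, we take
\[
D=\{|\Im\theta|\le h/2,\ |\tau-\tau_*|\le3\rho,\ \operatorname{dist}(z,\mathcal Z)\le G_0^{-0.1}/2\}
\]
and the weights $(G_0\rho^2,\rho,G_0^{-3}\rho)$. By (F2), we can take
\[
\nu=\frac{Cn}{G_0\rho}=\frac{C'n^2Q}{G_0}=O(G_0^{-1/4}).
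\]
The change moves $\tau$ by $O(\nu\rho)$ and $z$ by $O(nG_0^{-4})$. The remainder is $O(\exp(-cG_0^{1/4}))$. The three components of the autonomous part differ from those of $\langle X\rangle$ by $O(\nu\rho)$, $O(\nu G_0^{-1})$ and $O(\nu G_0^{-4})$.

By (F1), the autonomous part is $2\pi/n$-periodic in $\theta$, and its $\tau$-component has zero mean in $\theta$. Hence this component is $O(e^{-nh/4})$ for $|\Im\theta|\le h/4$.

The second time, we take for $D$ the real set in the statement, with weights $(h/4,\rho,G_0^{-0.1}/4)$. The $\tau$-component is now smaller than any power of $G_0^{-1}$. So we can take
\[
\nu=Cn\big(\rho/h+G_0^{-3.9}\big)=O(G_0^{-3.05}),\qquad\nu'=O(\exp(-cG_0^{1/4})).
\]
This gives the stated remainder. The bound on $Z_\tau$ follows from periodicity, as before. Finally, for real $\theta$, the time mean of $X_z$ differs from its mean over $(\theta,s)$ by $O(e^{-h})$. So (F3) gives the claim on $Z_z$.
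\end{proof}

\subsection{Proof of Theorem \ref{thm:conf}}

We argue for $|s|\le e^{G_0^3}$, as long as $\operatorname{dist}(z,\mathcal Z)\le G_0^{-0.1}/8$.

We first confine $\tau$. Choose a prime $n\in[Q^2,2Q^2]$, and let $\tau_*=2\pi m/n$ with $n\nmid m$. Then $nh\ge G_0^{3.2}$. By Lemma \ref{lem:res}, while $|\tau-\tau_*|\le\rho$, the transformed variable $\tau$ changes by at most $e^{-G_0^3}$, jumps included. So the orbit cannot cross the interval $[\tau_*-\rho,\tau_*+\rho]$. Consecutive values of $\tau_*$ are at most $4\pi/n$ apart, and $\rho=o(1/n)$. Therefore
\[
|\tau-\tau_1|\le6\pi Q^{-2}.
\]

We next confine $G$. By Dirichlet's theorem, there is $\tau_*=2\pi m/n$ in lowest terms with $n\le Q$ and $|\tau_1-\tau_*|\le2\pi/(nQ)$. For this choice the orbit stays in $|\tau-\tau_*|\le8\pi/(nQ)<\rho/2$, so Lemma \ref{lem:res} applies at all times. Let $\mathcal H$ be the Hamiltonian of $Z$. Since $\beta=O(G_0^{-6})$, its derivatives in $\theta$ and $\tau$ are $O(G_0^{-6})$. By the estimate for $Z_z$,
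\[
\mathcal H=\mathrm{const}-2\pi\kappa G_0^{-1}G^{-3}+O(Q^3G_0^{-5}).
\]
Along the orbit $\mathcal H$ changes by at most $e^{-G_0^3}$. Hence $G$ changes by $O(Q^3)=O(G_0^{0.45})$.

This implies $\operatorname{dist}(z,\mathcal Z)=O(G_0^{-1/4})$, also for nearly circular orbits. So our assumption on $z$ is never violated. In case (B), the angular momentum between two returns differs from its value on $\Sigma$ by $O(G_0^{-3})$, by \eqref{eq:binet} and \eqref{eq:turn}. \qed

\section{Construction of the drifting orbits}\label{sec:drift}

We prove Theorem \ref{thm:drift}. We work in the layer
\[
|\log(I/I_*)|\le G_0^2,\qquad|G-G_0|\le2 .
\]
There $|P'(I)|\eps=K^{1+o(1)}$, $I=\eps^{2/5+o(1)}$ and $|\mathbf k|\le\eps e^{CG_0^2}$. By Theorems \ref{thm:return} and \ref{thm:kick}, the return map satisfies
\begin{gather}
\sigma^+-\tau^+=\sigma+o(1),\qquad g^+=g+6\pi\kappa G_0^{-4}(1+o(1)),\label{eq:R1}\\
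(I,\cJ)^+=(I,\cJ)+2\Re\big(e^{i\sigma}\mathbf k(0,g,G)\big)+O(\eps^{1.3}).\label{eq:R2}
\end{gather}
The map induced by $\cS_0$ on $(g,G)$ has Lipschitz constant $1+O(G_0^{-4})$. So, on any arc with $\osc I\le\eps$,
\begin{equation}\label{eq:R3}
\osc(g,G)^+\le(1+CG_0^{-4})\osc(g,G)+\eps^{0.99}.
\end{equation}
Finally, on complex unit polydiscs in $(\sigma,\tau,g,G)$, the map $\mathcal T\circ\cS$ differs from the linear map $(\sigma+\tau,\tau,g,G)$ by at most $K^{1+o(1)}$. By Cauchy estimates and Theorem \ref{thm:return}(b),
\begin{equation}\label{eq:R4}
\|D\cR\|+\|D^2\cR\|\le K^{1+o(1)}\qquad\text{in these coordinates.}
\end{equation}

\subsection{One precession of the pericentre}

The next lemma moves $(I,\cJ)$ in a prescribed direction. Put $N=\lceil G_0^4/2\kappa\rceil$.

\begin{lem}\label{lem:block}
Let $\gamma_0$ be an admissible arc on which $|\log(I/I_*)|\le G_0^2/2$ and $|G-G_0|\le3/2$. Let $\xi\in\mathbb R^2$ be a unit vector. Then $\gamma_0$ has a subarc on which $\cR^N$ is defined and the change $\Delta$ of $(I,\cJ)$ under $\cR^N$ satisfies
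\begin{equation}\label{eq:gain}
\xi\cdot\Delta\ge\eps e^{-3G_0^2},\qquad|\Delta|\le\eps^{0.9}.
\end{equation}
The image of this subarc is admissible, with the better bounds
\begin{equation}\label{eq:better}
\osc(\sigma-\tau)+\tfrac12G_0^3\le\osc\sigma\le CG_0^{4.6},\qquad\osc(g,G)\le\eps^{0.9},\qquad\Lambda\le\exp(3G_0^{4.1}).
\end{equation}
\end{lem}

\begin{proof}
We construct arcs $\gamma_1,\dots,\gamma_N$, each a subarc of the image of the previous one. They will satisfy $\osc\sigma,\osc\tau\le G_0^6$. This implies $\osc I\le\eps$ and, by \eqref{eq:R3}, $\osc(g,G)\le C\eps^{0.8}$. By \eqref{eq:R2}, $(I,\cJ)$ changes by at most $\eps^{0.9}$ in $N$ steps. So all the arcs lie in the layer.

Let $j$ be a value of $\cJ$ on $\gamma_0$. Let $(I_n,g_n)$ be a value of $(I,g)$ on $\gamma_n$, and put $\mathbf k_n=(a_n,b_n)=\mathbf k(0,g_n,\mathcal G_j(g_n))$. On $\gamma_n$ we may replace $\mathbf k(0,g,G)$ by $\mathbf k_n$ in \eqref{eq:R2}. With \eqref{eq:R1}, this gives
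\begin{equation}\label{eq:std}
\sigma^+=2\sigma-(\sigma-\tau)+2P'(I_n)\Re(a_ne^{i\sigma})+o(1)\qquad\text{on }\gamma_n .
\end{equation}

Call step $n$ \emph{good} if $|a_n|>\eps e^{-3G_0^2}$, and \emph{bad} otherwise. By \eqref{eq:R1}, the points $g_n$ advance by almost equal steps through a total angle $3\pi(1+o(1))$. Apply Theorem \ref{thm:kick}(c), with the vector $(1,0)$, to each half of the sequence. Whatever subarcs we choose, there are at most $2G_0^{8/5}$ bad steps.

Say that an arc has \emph{type} $(A,B)$ if $\osc(\sigma-\tau)\le A$ and $\osc\sigma=A+B$. The arc $\gamma_0$ has type $(A,G_0^2)$ with $A\le G_0^5$.

\emph{Good steps.} Let $F$ be the function of Theorem \ref{thm:kick}(c) for $\xi$. Since $\osc\sigma\ge4\pi$, there is a subarc on which $\sigma$ ranges over an interval of length $2\pi/3$ and
\begin{equation}\label{eq:good}
2\Re\big(e^{i\sigma}F(g_n)\big)\ge|F(g_n)|.
\end{equation}
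On any interval of this length, the cosine has oscillation at least $1/2$. Also $|P'(I_n)a_n|\ge K^{0.9}$. By \eqref{eq:std}, $\osc\sigma^+\ge K^{0.9}/2$ on our subarc. So its image contains at least $K^{3/4}$ non-overlapping subarcs with $\osc\sigma^+=7+G_0^3$. By \eqref{eq:R1} they have type $(7,G_0^3)$. We take for $\gamma_{n+1}$ the one with the shortest parameter interval. Its length is at most $K^{-3/4}$.

\emph{Bad steps.} Let $\gamma_n$ have type $(A,B)$, and put $k=\lfloor(A+B)/2\pi\rfloor$. Take a subarc on which $\sigma$ ranges over an interval of length exactly $2\pi k$, with the extreme values at the ends. The trigonometric term in \eqref{eq:std} has the same value at the two ends. Hence
\[
\osc\sigma^+\ge4\pi k-A-o(1)\ge2\pi k+B-2\pi-o(1).
\]
By \eqref{eq:R1}, $\osc(\sigma^+-\tau^+)\le A^+:=2\pi k+1/10$. So the image has a subarc of type $(A^+,B-7)$, and $A^+\le A+B+1$. We take it as $\gamma_{n+1}$.

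As there are at most $2G_0^{8/5}$ bad steps, we always have $B\ge G_0^2/2$ and $A+B\le2G_0^5$. So the construction can be carried out. The last arc satisfies the first bound in \eqref{eq:better}.

\emph{The gain.} Put $M=\max_{\mathbb T}|F|$. By Theorem \ref{thm:kick}(c), $M\ge\eps e^{-3G_0^2}$, and $|F(g_n)|\ge M/2$ for at least $cG_0^{12/5}$ values of $n$. Almost all of these steps are good. A bad step loses at most $2M$. By \eqref{eq:R2} and \eqref{eq:good},
\[
\xi\cdot\Delta\ge\big(cG_0^{12/5}-CG_0^{8/5}\big)M-CN\eps^{1.3}\ge M .
\]
This proves \eqref{eq:gain}.

\emph{The derivatives.} Write $\Lambda_n=\Lambda(\gamma_n)$, and let $l_n$ be the length of the parameter interval selected at step $n$. By \eqref{eq:R4},
\[
\|\gamma_{n+1}''\|_\infty\le K^{1+o(1)}l_n^2\Lambda_n^2 .
\]
Every $C^2$ function on $[0,1]$ satisfies $\|f'\|_\infty\le C\osc f+C(\|f''\|_\infty\osc f)^{1/2}$. All coordinates have oscillation at most $G_0^6=K^{o(1)}$ on $\gamma_{n+1}$. Therefore $\Lambda_{n+1}\le K^{o(1)}(1+K^{1/2}l_n\Lambda_n)$. This gives
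\[
\Lambda_{n+1}\le K\Lambda_n\ \text{ at bad steps},\qquad\Lambda_{n+1}\le\max(K,K^{-1/5}\Lambda_n)\ \text{ at good steps}.
\]
Now $N\log K\asymp G_0^{6.5}$, while $\log\Lambda_0\le G_0^5$. So for $n\ge N/2$,
\[
\Lambda_n\le K^{1+2G_0^{8/5}}\le\exp(3G_0^{4.1}).
\]

Finally, $\gamma_N$ is the image of a subarc of $\gamma_{\lceil N/2\rceil}$ of parameter length at most $K^{-N/4}$. By the last bound, $\osc(g,G)\le\eps$ on that subarc. By \eqref{eq:R3}, $\osc(g,G)\le CN\eps^{0.99}\le\eps^{0.9}$ on $\gamma_N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:drift}}

In the plane $(I,\cJ)$, join a point of the given arc to the point $(I_*(G_0\pm1),G_0\pm1)$ by a straight segment. The function $\log I_*$ changes by $(\frac25+o(1))G_0^2$ from $G_0$ to $G_0\pm1$, and $\eps^{1/2}$ is much smaller than $I_*e^{-G_0^2}$. So Lemma \ref{lem:block} applies to all admissible arcs within $4\eps^{1/2}$ of the segment.

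Place $O(\eps^{-1/2})$ targets along the segment, at most $\eps^{1/2}$ apart, the last one at its end. The projection of an admissible arc to this plane has diameter $O(\eps^{0.8})$. While its distance to the current target is at least $\eps^{1/2}$, we apply Lemma \ref{lem:block} with $\xi$ pointing from the arc to the target. By \eqref{eq:gain}, the distance from every point to the target decreases by at least
\[
\eps e^{-3G_0^2}-C\eps^{0.3}|\Delta|-\eps^{-1/2}|\Delta|^2\ge\tfrac12\eps e^{-3G_0^2}.
\]
When the distance is less than $\eps^{1/2}$, we pass to the next target. We reach the last target after $O(\eps^{-1}e^{3G_0^2})$ applications of the lemma.

Each application consists of $N$ returns, and each return lasts at most $(K/\eps)^{3/5}e^{CG_0^2}$. The total time is at most
\[
\eps^{-8/5}K^{3/5}e^{CG_0^2}\le\exp\big(\tfrac8{15}G_0^3+\tfrac23G_0^{5/2}\big).
\]

We now transfer the last arc to the section associated with $G_0\pm1$. By Theorem \ref{thm:return}(d), this changes $(\sigma,\tau)$ by $o(1)$ and $(I,g,G)$ by at most $\eps$. It multiplies $\Lambda$ by at most $e^{CG_0^3}$. By \eqref{eq:better}, and since $\cJ=G+O(1/G_0)$, the result is a $(G_0\pm1)$-arc. The bounds on $G$ and $|q|$ between the returns follow from \eqref{eq:binet} and \eqref{eq:turn}. \qed

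\appendix

\section{The 2-body problem near a complex collision}\label{app:kepler}

\begin{lem}\label{lem:kepler}
There are canonical Kepler elements $X=(v,E,\gamma,G)$, given for small $EG^2$ by
\[
v=u-G^3\hat u(EG^2),\qquad\gamma=g+\hat\gamma(EG^2),
\]
where $\hat u$ and $\hat\gamma$ are holomorphic, $\hat u(0)=i/3$ and $\hat\gamma(0)=0$. They have the following property.

Let $X_0=(v,0,g,G)$ with $-G_0^3/2\le\Im v<0$, $|\Re v|\le2T_0$ and $|G-G_0|\le c_0G_0$. Put $d=|v|$. Then $q$, $\bar q$ and $r$ are holomorphic on the ball $\|X-X_0\|_d\le c$, and there
\[
|q|\asymp|e^{ig}|\,d/G_0,\qquad|\bar q|\asymp|e^{-ig}|\,G_0^2,\qquad|r|\asymp(G_0d)^{1/2}.
\]
At $X_0$, as $d/G_0^3\to0$, we have $q\sim ie^{ig}v/G$ and $r\sim(2iGv)^{1/2}$.
\end{lem}

\begin{proof}
We use the Levi-Civita time $s$. Put $k^2=E/2$, $\mathrm S=k^{-1}\sinh ks$ and $\mathrm C=\cosh ks$. Direct substitution shows that
\[
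q=-\tfrac12e^{i\gamma}\mathrm S^2,\quad\bar q=-2e^{-i\gamma}\big(iG\mathrm C+\tfrac12\mathrm S\big)^2,\quad r=\mathrm S\big(iG\mathrm C+\tfrac12\mathrm S\big),\quad v=\int_0^sr\,ds'
\]
is a Kepler orbit with time $v$, energy $E$ and angular momentum $G$.

The fields $\partial_v$ and $\partial_\gamma$ are the Hamiltonian fields of $E$ and $G$. So the symplectic form is $dE\wedge dv+dG\wedge d\gamma$, plus a multiple of $dE\wedge dG$ with a coefficient independent of $v$. Write $q=\xi_1^2$ and $\bar q=\xi_2^2$. The form equals $2(d\xi_2'\wedge d\xi_1+d\xi_1'\wedge d\xi_2)$, where a prime denotes $\partial_s$. As $v\to0$ with $\gamma$ fixed, $\xi_1\to0$ and $\xi_1'$ tends to a constant. Hence the extra coefficient vanishes, and the elements are canonical.

For $E=0$ we have $v=iGs^2/2+s^3/6$, and $r$ vanishes only at $v=0$ and $v=-2iG^3/3$. The pericentre is at $s=-iG$, where $v=-iG^3/3$ and $q=e^{i\gamma}G^2/2$. It is a simple zero of $r'$. By the implicit function theorem and homogeneity, we obtain $\hat u$ and $\hat\gamma$. The branch $s(v)$ through the pericentre tends to $0$ as $v\to0$, as one sees along the segment from $-iG$ to $0$. This gives the last assertion.

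Finally, put $s=(d/G_0)^{1/2}\tilde s$, $E=G_0\tilde E/d$, $v=d\tilde v$, $G=G_0\tilde G$ and $\rho=(d/G_0^3)^{1/2}$. Then
\[
\tilde v=\int_0^{\tilde s}\tilde{\mathrm S}\,\mathrm B,\qquad q=-\frac{d}{2G_0}e^{i\gamma}\tilde{\mathrm S}^2,\qquad\bar q=-2G_0^2e^{-i\gamma}\mathrm B^2,\qquad\text{where }\mathrm B=i\tilde G\tilde{\mathrm C}+\tfrac\rho2\tilde{\mathrm S}.
\]
At the points $X_0$ we have $\tilde E=0$ and $|\tilde v|=1$, and $(\rho,\tilde s,\tilde G)$ ranges over a bounded set. Neither $\tilde{\mathrm S}$ nor $\mathrm B$ vanishes on the closure of this set. So the implicit function theorem applies uniformly, and gives the estimates.
\end{proof}

\section{The averaging lemma}\label{app:av}

The following is Neishtadt's theorem \cite{Nei}, in the form we need. Given positive weights $w_i$, we give $\mathbb C^k$ the norm $\max|z_i|/w_i$. We write $D_\rho$ for the $\rho$-neighbourhood of a set $D\subset\mathbb C^k$.

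\begin{lem}\label{lem:av}
There are $\nu_0,c,C>0$, depending only on $k$, with the following property. Let $X(z,t)$ be a vector field which is holomorphic on $D_1$, and $T$-periodic and piecewise continuous in $t$. Suppose that
\[
T\|X\|\le\nu\le\nu_0,\qquad T\|X-\langle X\rangle\|\le\nu'\le2\nu .
\]
Then a $T$-periodic change of variables $\Phi_t:D_{1/2}\to D_1$ transforms $X$ into $Z(z)+R(z,t)$, where
\[
\|\Phi_t-\id\|\le C\nu',\qquad T\|Z-\langle X\rangle\|\le C\nu\nu',\qquad T\|R\|\le C\nu'e^{-c/\nu}.
\]
The change depends only on $X$ and $\nu$, and not on $D$. The construction preserves each of the following properties: reality; analyticity in $t$ on a strip where the hypotheses hold; being Hamiltonian; and invariance of the field, or of its Hamiltonian, under a translation of $(z,t)$.
\end{lem}

\begin{proof}
We may take $T=1$. Write $X=Z+R$ with $Z=\langle X\rangle$. Let $Y_t$ be the primitive of $R$ in $t$ with zero mean, so that $\|Y\|\le\|R\|$. Let $\phi^s$ be the flow of $Y_t$, with $t$ frozen. The change $\phi^1$ transforms $X$ into
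\[
(\phi^1)^*X-\int_0^1(\phi^s)^*R\,ds=Z+\int_0^1(\phi^s)^*[Y,Z+sR]\,ds .
\]
If we reduce the neighbourhood by $\rho\ge C\nu$, Cauchy estimates bound the last integral by $C\nu\|R\|/\rho$. We add its mean to $Z$ and take the rest as the new $R$.

Do this once with $\rho=1/4$. The new $R$ and the change of $Z$ are $O(\nu\nu')$. Then do it $\lfloor1/(4C'\nu)\rfloor$ times with $\rho=C'\nu$, where $C'$ is so large that each step halves $\|R\|$. Summing the geometric series gives the estimates. Each step is given by a formula which does not involve $D$, and which preserves the properties listed.
\end{proof}

\end{document}
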